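\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\TT{{\mathbb T}}
\def\cA{{\mathcal A}}
\def\cN{{\mathcal N}}
\def\cR{{\mathcal R}}
\def\e{\mathrm{e}}
\def\i{\mathrm{i}}
\def\res{{\mathrm{res}}}
\def\nr{{\mathrm{nr}}}
\def\ad{\operatorname{ad}}

\begin{document}

\title[Pair correlation for Schr\"odinger operators]
{Poisson pair correlation for magnetic Schr\"odinger operators on flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the eigenvalues of $(-\i\nabla-A)^2+V$ on a flat two-torus have Poisson pair correlation for every smooth vector potential $A$ and every bounded potential $V$, provided the torus or the mean of $A$ is diophantine and the unperturbed spectrum has no symmetries. If there are symmetries, the limit contains an additional term, which we compute from the magnetic field. In dimension three we obtain Poisson pair correlation for every smooth electric potential on the cubic torus, at diophantine quasi-momentum. The fields need not be small, random or separable.
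\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
According to a conjecture of Berry and Tabor \cite{BT}, the high energy levels of a typical system with integrable classical limit are locally distributed like a Poisson process. We study this conjecture for the eigenvalues $\lambda_1\leq\lambda_2\leq\cdots$ of
$$
H=(-\i\nabla-A)^2+V
$$
on a flat torus $\TT$ of dimension $k=2$ or $3$, where $A\in C^\infty(\TT,\RR^k)$ and $V\in L^\infty(\TT,\RR)$. The classical motion is in general not integrable, but at high energy it approaches the geodesic flow of $\TT$.

Let $L\subset\RR^k$ be the lattice of those $\theta$ for which $\e^{\i\theta\cdot x}$ is a function on $\TT$. Let $\alpha$ be the mean of $A$, and put $\Lambda=L-\alpha$. Adding a constant to $A$ changes the quasi-momentum, so the $\lambda_j$ are the Bloch eigenvalues of a particle in a periodic electromagnetic field.

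If $A$ is constant and $V=0$, the eigenvalues are the numbers $|\xi|^2$, $\xi\in\Lambda$, and their pair correlation is well understood. For $k=2$ it was found by Sarnak \cite{Sa} for almost all tori, and under diophantine conditions by Eskin, Margulis and Mozes \cite{EMM}, Marklof \cite{M1}, and Margulis and Mohammadi \cite{MM}; a rate is given in \cite{LMW}. For $k=3$ see \cite{M2} and the recent work of Kim, Marklof and Welsh \cite{KMW}. Rudnick and Wigman \cite{RW} carried the result of \cite{EMM} over to the Robin problem on rectangles, which is separable. Here we treat arbitrary fields, for which there is no formula for the spectrum.

\subsection{}
Put $X_j=\lambda_j^{k/2}$ for the positive eigenvalues. By Weyl's law this sequence has constant mean density $D$, equal to the volume of the unit ball divided by the covolume of $L$. Its pair correlation function is
$$
R_2[a,b](X)=\frac1{DX}\#\{i\neq j:\ X_i,X_j\in[X,2X],\ X_i-X_j\in[a,b]\},
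$$
and the Poisson prediction for the limit is $D(b-a)$.

\subsection{}
Write $\|\cdot\|_\ZZ$ for the distance to the nearest integer. A vector $(\beta_1,\beta_2)$ is {\em diophantine} if $\max_j\|q\beta_j\|_\ZZ\gg q^{-\kappa}$ for some $\kappa$ and all integers $q\geq1$. For $k=2$ we call $\alpha$ diophantine if its coordinate vector in a basis of $L$ is. We call $L$ diophantine if $(g_{12}/g_{11},g_{22}/g_{11})$ is, where $(g_{ij})$ is the Gram matrix of a basis.

A {\em symmetry} of $\Lambda$ is an orthogonal map $\gamma$ such that $\Lambda\cap\gamma^{-1}\Lambda$ has positive density $c_\gamma$ in $\Lambda$. Symmetries other than the identity cause systematic multiplicities among the $|\xi|^2$.

\subsection{Theorem}\label{thm1}
{\em Let $k=2$. Suppose that $L$ or $\alpha$ is diophantine, and that the identity is the only symmetry of $\Lambda$. Then for every smooth $A$ with mean $\alpha$, every bounded $V$ and all $a<b$,
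$$
\lim_{X\to\infty}R_2[a,b](X)=D(b-a).
$$}

In a basis of $L$, a symmetry $\gamma$ and the vector $(\gamma-1)\alpha$ are both rational. The hypotheses therefore hold on every torus if the coordinates of $\alpha$ are diophantine and, together with $1$, linearly independent over $\QQ$. This covers almost all $\alpha$, and for instance $(\sqrt2,\sqrt3)$.

Since $A$ is periodic, the magnetic field $B=\partial_1A_2-\partial_2A_1$ has mean zero. This restriction cannot be dropped, because the levels in a nonzero constant field form an arithmetic progression.

When there are symmetries, the field is visible in the limit. In terms of the Fourier coefficients of $B$, define for unit vectors $u$
$$
f(u)=\sum_{\theta\in L\setminus\{0\}}\frac{|\hat B(\theta)|^2}{(\theta\cdot u)^2}.
$$
The sum is finite for almost all $u$, but unbounded unless $B=0$. Let $\nu_\gamma$ be the distribution of $f(u)-f(\gamma u)$, for $u$ uniformly distributed on the circle. Theorem \ref{thm1} is a special case of the following.

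\subsection{Theorem}\label{thm2}
{\em Let $k=2$, and suppose that $L$ or $\alpha$ is diophantine. Then for every smooth $A$ with mean $\alpha$ and every bounded $V$,
$$
\lim_{X\to\infty}R_2[a,b](X)=D(b-a)+\sum_{\gamma\neq1}c_\gamma\,\nu_\gamma([a,b]),
$$
provided $a,b$ are not atoms of the measures in the sum, which runs over the symmetries of $\Lambda$.}

In dimension three the mean spacing of the $\lambda_j$ tends to zero, so that already a bounded potential is a large perturbation.

\subsection{Theorem}\label{thm3}
{\em Let $L=\ZZ^3$ and let $A=\alpha$ be constant. Suppose that for some $\kappa<1$ and $\tau<\infty$
$$
\max_j\|q\alpha_j\|_\ZZ\gg q^{-\kappa}\quad(q\geq1),\qquad
\|\theta\cdot\alpha\|_\ZZ\gg|\theta|^{-\tau}\quad(\theta\in\ZZ^3\setminus\{0\}).
$$
Then for every smooth $V$ and all $a<b$ we have $R_2[a,b](X)\to D(b-a)$.}

These conditions hold for almost all $\alpha$, and for all algebraic $\alpha$ with $1,\alpha_1,\alpha_2,\alpha_3$ linearly independent over $\QQ$ \cite{Sch}.

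\subsection{}
Asymptotic formulas for a density one subsequence of the $\lambda_j$ are known \cite{FKT,Fr,Ka,BLM}. They do not determine the pair correlation, since a subsequence of density zero can contribute most of the close pairs. For $k=2$ and constant $A$ the min-max principle rules this out. For variable $A$, and for $k=3$, the perturbation at energy $\lambda$ is of order $\lambda^{1/2}$ mean spacings and that argument fails. The main work in this paper is to show that the resonant levels do not cluster. Our results concern the pair correlation only; we make no claim about the distribution of gaps.

\section{Smoothing}

\subsection{}
We first state the results on quadratic forms that we use, and then reduce Theorems \ref{thm2} and \ref{thm3} to a mean square approximation. Throughout, $R$ is large and
$$
s=R^{2-k},\qquad I=[\tfrac12R^2,3R^2].
$$
Thus $s$ is the order of the mean spacing in $I$. The norm of $L^2(I,d\lambda)$ is denoted by $\|\cdot\|_I$.

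\subsection{Theorem}\label{MM}
(\cite[Theorem 1.9 and the paragraph before it]{MM}, extending \cite{EMM,M1}.)
{\em Let $k=2$, and let $L$ or $\alpha$ be diophantine. Then $\Lambda$ has at most four symmetries. Let $\Omega\subset\RR^4$ be a star-shaped domain with positive continuous radial function, and let $a<b$. The number of $(\xi,\xi')\in\Lambda^2$ in the region
$$
\{(\xi,\xi')\in R\Omega:\ a<|\xi|^2-|\xi'|^2<b\}
$$
with $\xi'\neq\gamma\xi$ for all symmetries $\gamma$ is asymptotic, as $R\to\infty$, to the volume of the region divided by the covolume of $L^2$.}

The exceptional subspaces of \cite{MM} are here the graphs of the symmetries. The sets $\Omega\times(a,b)$ are closed under intersection and generate the Borel sets, so they determine the vague limit of the rescaled counting measures. Adding the points on the graphs, we get for continuous $\Phi$ of compact support in $(0,\infty)\times S^1\times S^1\times\RR$
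\begin{multline}\label{dir}
\frac1{R^2}\sum_{\xi,\xi'\in\Lambda}
\Phi\Big(\frac{|\xi|^2}{R^2},\frac{\xi}{|\xi|},\frac{\xi'}{|\xi'|},|\xi|^2-|\xi'|^2\Big)\\
\to D^2\int\Phi(r,u,u',t)\,dr\,du\,du'\,dt+D\sum_\gamma c_\gamma\int\Phi(r,u,\gamma u,0)\,dr\,du,
\end{multline}
where $du$ is the uniform probability measure.

\subsection{Theorem}\label{Mar}
(\cite[Theorem 2.2]{M2}.)
{\em Let $\alpha$ be as in Theorem \ref{thm3}. For continuous $\Phi$ of compact support in $(0,\infty)\times\RR$,
$$
\frac1{R^3}\sum_{\xi,\xi'\in\Lambda}\Phi\Big(\frac{|\xi|^2}{R^2},\frac{|\xi|^2-|\xi'|^2}{s}\Big)
\to4\pi^2\!\iint\Phi(r,t)\,r\,dr\,dt+2\pi\!\int\Phi(r,0)\,r^{1/2}dr .
$$}

\subsection{}
For $k=2$ and $0<\omega\leq1$ put
$$
f_\omega(u)=\sum_{\theta\neq0}\frac{|\hat B(\theta)|^2}{\max(|\theta\cdot u|,\ \omega|\theta|^{-4})^2}.
$$
This function is $O(\omega^{-2})$, has Lipschitz constant $O(\omega^{-3})$, and increases to $f$ almost everywhere as $\omega\to0$. With $\bar V$ the mean of $V$, define model levels by
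$$
E_\xi=|\xi|^2+\bar V+f_\omega(\xi/|\xi|)\quad(k=2),\qquad E_\xi=|\xi|^2+\bar V\quad(k=3).
$$
For real $\varphi\in C_c^\infty(\RR)$ we compare
$$
\Theta_\varphi(\lambda)=\sum_j\varphi\Big(\frac{\lambda_j-\lambda}s\Big)
\qquad\text{and}\qquad
\Theta^*_\varphi(\lambda)=\sum_{\xi\in\Lambda\setminus\{0\}}\varphi\Big(\frac{E_\xi-\lambda}s\Big).
$$

\subsection{Main Theorem}\label{main}
{\em Under the hypotheses of Theorem \ref{thm2},
$$
\limsup_{R\to\infty}R^{-1}\|\Theta_\varphi-\Theta_\varphi^*\|_I\ll\omega^{1/200},
$$
uniformly in $\omega$. Under the hypotheses of Theorem \ref{thm3}, $\|\Theta_\varphi-\Theta^*_\varphi\|_I=o(R)$.}

\subsection{Theorem \ref{main} $\Rightarrow$ Theorems \ref{thm2} and \ref{thm3}}
Let $\psi$ be continuous with compact support in $(\frac12,3)$, let $g\in C_c(\RR)$, and put
$$
C_R(\psi,g)=R^{-k}\sum_{i,j}\psi\Big(\frac{\lambda_i}{R^2}\Big)g\Big(\frac{\lambda_i-\lambda_j}s\Big).
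$$
Define $C^*_R$ in the same way from the model levels. For $k=2$, apply \eqref{dir} to $\Phi=\psi(r)g(t+f_\omega(u)-f_\omega(u'))$. This gives
\begin{equation}\label{model}
C_R^*(\psi,g)\to D\int\psi\;\Big(D\int g+\sum_\gamma c_\gamma\int g\big(f_\omega(u)-f_\omega(\gamma u)\big)du\Big).
\end{equation}
For $k=3$ the limit is given by Theorem \ref{Mar}. The same formulas hold for any $\psi\in C_c(0,\infty)$. Hence $\limsup R^{-1}\|\Theta^*_\varphi\|_I$ is bounded independently of $\omega$, and Theorem \ref{main} gives $\|\Theta_\varphi\|_I\ll R$. Taking $\varphi\geq0$, we see that the measures $C_R$ are locally bounded.

If $g(t)=\int\varphi_1(y)\varphi_2(y-t)\,dy$, the uniform continuity of $\psi$ now gives
$$
C_R(\psi,g)=R^{-2}\int\psi(\lambda/R^2)\,\Theta_{\varphi_1}(\lambda)\Theta_{\varphi_2}(\lambda)\,d\lambda+o(1),
$$
and likewise for $C_R^*$. By the Cauchy--Schwarz inequality, $\limsup|C_R-C_R^*|$ is $O(\omega^{1/200})$ for $k=2$ and zero for $k=3$. Let $\omega\to0$. Then $C_R(\psi,g)$ tends to the right side of \eqref{model} with $f$ in place of $f_\omega$, or to the limit in Theorem \ref{Mar}. By density this holds for all $g\in C_c(\RR)$.

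By Weyl's law, the terms $i=j$ account for $\gamma=1$ in \eqref{model} and for the last term in Theorem \ref{Mar}. Approximating characteristic functions from above and below yields Theorem \ref{thm2}. For $k=3$ take $X=R^3$, $r=\lambda_i/R^2$ and $t=(\lambda_i-\lambda_j)/s$, so that $X_i-X_j=\frac32r^{1/2}t+o(1)$. The limit of $R_2[a,b]$ is then $D^{-1}4\pi^2(b-a)\int_1^{2^{2/3}}\frac23r^{1/2}dr=D(b-a)$.
\qed

\section{Outline of the proof of Theorem \ref{main}}

Let $k=2$. We compute the trace $\Theta_\varphi$ in a basis indexed by $\xi\in\Lambda$. If the direction of $\xi$ stays at distance about $\omega$ from the rational directions of small height, a normal form supplies an approximate eigenfunction with energy close to $E_\xi$ (Section \ref{secnf}). The remaining $\xi$ contribute at most the square of a Hilbert--Schmidt norm of the resolvent (Section \ref{secqm}). This quantity is additive in the set of $\xi$, so we may use a different normal form at each dyadic distance from the resonances.

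At distance $\omega$ the levels are displaced by $\omega^{-2}$. Counting all pairs in a sector of opening $\omega$ whose unperturbed energies differ by $\omega^{-2}$ gives about $R^2$ pairs for each dyadic $\omega$, which is as large as the main term. We gain a power of $\omega$ by cutting the sector into thinner ones, on which the displacement varies less. This requires a bound for pairs in thin sectors with no logarithmic loss (Section \ref{secdio}). The normal form breaks down near $\omega=R^{-1/2}$, and there we use wave packets (Section \ref{secmain}). Dimension three is treated in Section \ref{sec3}.

\section{Quasimodes}\label{secqm}

\subsection{}
Give $\TT$ volume one. After a gauge transformation $\operatorname{div}A=0$, that is, $\hat A(\theta)\cdot\theta=0$. In the orthonormal basis $e_\xi=\e^{\i(\xi+\alpha)\cdot x}$, $\xi\in\Lambda$, we have $H=H_0+W+Q$, where
$$
H_0e_\xi=|\xi|^2e_\xi,\qquad We_\xi=-2\sum_{\theta\neq0}(\hat A(\theta)\cdot\xi)\,e_{\xi+\theta},\qquad Q=|A-\alpha|^2+V .
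$$
For $k=3$ we have $W=0$. Put $\langle t\rangle=(1+t^2)^{1/2}$, $\cR=(H-\lambda-\i s)^{-1}$ and
$$
m_v(\lambda)=s^2\|\cR v\|^2,\qquad m_S=\sum_{\xi\in S}m_{e_\xi}\quad(S\subset\Lambda).
$$

\subsection{Lemma}\label{qm}
{\em Let $\|v\|=1$ and $\|(H-E)v\|\leq r$, with $E$ real. Then
$$
\int_\RR m_v\,d\lambda=\pi s,\qquad
m_v(\lambda)\ll\Big\langle\frac{E-\lambda}{s+r}\Big\rangle^{-2},\qquad
\Big|\Big(\varphi\Big(\frac{H-\lambda}s\Big)v,v\Big)\Big|\ll m_v(\lambda).
$$
If $r\leq s$, then also
$$
\Big|\Big(\varphi\Big(\frac{H-\lambda}s\Big)v,v\Big)-\varphi\Big(\frac{E-\lambda}s\Big)\Big|
\ll\frac rs\Big\langle\frac{E-\lambda}s\Big\rangle^{-2}.
$$}

\begin{proof}
The first and third statements follow from the spectral theorem. The second follows from $\|\cR\|\leq1/s$ and
\begin{equation}\label{resid}
(E-\lambda-\i s)\cR v=v-\cR(H-E)v .
\end{equation}
The spectral measure $\mu$ of $v$ satisfies $\int(t-E)^2d\mu\leq r^2$. Let $\varphi$ be supported in $[-C,C]$. If $|E-\lambda|\leq2Cs$, the last statement follows from the Lipschitz continuity of $\varphi$. Otherwise it follows from Chebyshev's inequality.
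\end{proof}

\subsection{Lemma}\label{pairs}
{\em Let $g_j\geq0$ be finitely many functions with $\int g_j\ll s$ and $g_j(\lambda)\ll\langle(E_j-\lambda)/\Delta\rangle^{-2}$. Then
$$
\Big\|\sum_jg_j\Big\|_I^2\ll s\,\#\{(i,j):|E_i-E_j|\leq\Delta\}.
$$}

\begin{proof}
Every $\lambda$ has distance at least $\frac12|E_i-E_j|$ from $E_i$ or from $E_j$. Hence $\int g_ig_j\ll s\langle(E_i-E_j)/\Delta\rangle^{-2}$. If $n_l$ of the $E_j$ lie in $[l\Delta,(l+1)\Delta)$, the sum over $i,j$ is $\ll s\sum_{l,l'}n_ln_{l'}\langle l-l'\rangle^{-2}\ll s\sum_ln_l^2$.
\end{proof}

We shall work in the annuli
$$
\cA=\{\xi\in\Lambda:\tfrac12R\leq|\xi|\leq2R\},\qquad
\cA'=\{\xi\in\Lambda:\tfrac13R\leq|\xi|\leq3R\}.
$$

\subsection{Lemma}\label{far}
{\em For $\lambda\in I$ we have $m_{\Lambda\setminus\cA}(\lambda)\ll R^{-1}$.}

\begin{proof}
Put $T=\max(R,|\xi|)$. It suffices to show $m_{e_\xi}\ll T^{-4}$ for $\xi\notin\cA$. If $|\xi|\leq0.6R$ or $|\xi|\geq1.9R$, then $||\xi|^2-\lambda|\gg T^2$. For $k=3$ apply Lemma \ref{qm} with $r=O(1)$.

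For $k=2$ that lemma, with $r=O(T)$, gives $\|\cR e_\xi\|\ll T^{-1}$ in this range. For $\xi\notin\cA$, use this bound for the terms of $We_\xi$ with $|\theta|\leq T/20$, and the rapid decay of $\hat A$ for the others. We obtain $\|\cR(W+Q)e_\xi\|\ll1$, and \eqref{resid} gives $\|\cR e_\xi\|\ll T^{-2}$.
\end{proof}

\section{Normal form}\label{secnf}

\subsection{}
The construction in this section is a version of the gauge transform of \cite{PS,BLM}. We include the proof because we need uniformity in the width $\rho$ of the resonance zones.

Let $\eta=\frac1{100}$ if $k=2$; for $k=3$ a value $\eta\leq\frac1{100}$ will be chosen later. Put $\epsilon=\eta/100$. Let $M=R$ if $k=2$ and $M=1$ if $k=3$, and suppose that
$$
R^{1/3}\leq\rho\leq R,\qquad \delta:=M\rho^{-2}\leq R^{-2\eta}.
$$
Fix a smooth real function $Q_1$ with the same mean as $Q$, and put $H_1=H_0+W+Q_1$. Constants in this section may depend on $Q_1$, but not on $R$ or $\rho$.

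\subsection{}
We identify a function $F(\theta,\xi)$ on $L\times\RR^k$ with the operator
$$
Fe_\xi=\sum_\theta F(\theta,\xi+\tfrac12\theta)\,e_{\xi+\theta}.
$$
Write $F\in S(K)$ if $|\partial_\xi^\beta F|\ll_{\beta,N}K\rho^{-|\beta|}(1+|\theta|)^{-N}$ for all $\beta$ and $N$. Such an operator has norm $O(K)$ on $\ell^2(\Lambda)$ and on $\ell^1(\Lambda)$. The product $FF'$ has symbol
$$
\sum_{\theta_1+\theta_2=\theta}F(\theta_1,\xi+\tfrac12\theta_2)F'(\theta_2,\xi-\tfrac12\theta_1).
$$
By the mean value theorem, therefore, $[S(K),S(K')]\subset S(KK'/\rho)$.

Fix a smooth even function $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
$$
F^\res=\chi\big(|\theta|^4\,\theta\cdot\xi/\rho\big)F,\qquad F^\nr=F-F^\res,\qquad \Gamma F=\frac{F^\nr}{2\,\theta\cdot\xi},
$$
with $\Gamma F=0$ where $\theta\cdot\xi=0$. If $F\in S(K)$ is self-adjoint, then so are $F^\res,F^\nr\in S(K)$. Moreover $\Gamma F\in S(K/\rho)$ is skew-adjoint, and $[\Gamma F,H_0]=-F^\nr$.

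The symbol of $W$ is $-2\hat A(\theta)\cdot\xi$ for $\theta\neq0$. Multiply it by $\chi(|\xi|/4R)$ to obtain $\tilde W$, and put $Y=\tilde W+Q_1\in S(M)$.

\subsection{Proposition}\label{nf}
{\em There is a self-adjoint $Z\in S(M)$ with
\begin{equation}\label{Z}
Z-Y-[\Gamma Y,\,Y-\tfrac12Y^\nr]\in S(M\delta^2),
\end{equation}
such that the unitary operator $U=\exp(-\Gamma Z)$ has the following properties.

{\rm(i)} If $|\xi|\leq3R$, then $\|H_1Ue_\xi-U(H_0+Z^\res)e_\xi\|\ll R^{-10}$.

{\rm(ii)} Let $t\geq R^\eta\max(1,M/\rho)$. Suppose that $S'$ contains all points of $\Lambda$ within distance $t$ of $S$, and that $S$ or $\Lambda\setminus S'$ lies in $\cA'$. Then, with $m^U_S=\sum_{\xi\in S}m_{Ue_\xi}$,
$$
m_S\leq2m^U_{S'}+O(R^{-10}),\qquad m_S^U\leq2m_{S'}+O(R^{-10}).
$$}

\begin{proof}
Fix $N$ with $M\delta^N\leq R^{-10}$. For self-adjoint $F\in S(M)$ put
$$
\Psi(F)=\sum_{j=1}^N(\ad\Gamma F)^j\Big(\frac{Y}{j!}-\frac{F^\nr}{(j+1)!}\Big).
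$$
Since $\ad\Gamma F$ maps $S(K)$ to $S(K\delta)$, we have $\Psi(F)\in S(M\delta)$. For the same reason, $F-F'\in S(K)$ implies $\Psi(F)-\Psi(F')\in S(K\delta)$. The operators $\Gamma F$ and $[\Gamma F,H_0]$ are bounded, so $\exp(\Gamma F)$ preserves the domain of $H_0$. Taylor's formula gives, in operator norm,
$$
\e^{\Gamma F}(H_0+Y)\e^{-\Gamma F}=H_0+Y-F^\nr+\Psi(F)+O(M\delta^N).
$$
Put $Z_0=Y$ and $Z_{j+1}=Y+\Psi(Z_j)$, so that $Z_{j+1}-Z_j\in S(M\delta^{j+1})$. Then $Z=Z_N$ satisfies \eqref{Z}, and
\begin{equation}\label{conj}
U^*(H_0+Y)U=H_0+Z^\res+O(R^{-10}).
\end{equation}

Conjugation by the translation through $x$ multiplies a symbol by $\e^{\i\theta\cdot x}$. All $x$-derivatives of the conjugate of $\Gamma Z$ thus have norm $O(M/\rho)$. By Duhamel's formula, the $n$-th derivatives of the conjugate of $U$ have norm $O(\max(1,M/\rho)^n)$. Hence, for every $n$,
\begin{equation}\label{loc}
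|(Ue_\xi,e_{\xi'})|\ll_n\big(\max(1,M/\rho)/|\xi-\xi'|\big)^n .
\end{equation}
Now $\|(W-\tilde W)e_{\xi'}\|$ is $O_n(R^{-n})$ for $|\xi'|\leq3.5R$ and $O(|\xi'|)$ otherwise. So (i) follows from \eqref{conj} and \eqref{loc}.

Let $P_S$ be the projection onto the span of the $e_\xi$, $\xi\in S$. Then $m_S=s^2\|\cR P_S\|_{\rm HS}^2$ and $m^U_S=s^2\|\cR UP_S\|^2_{\rm HS}$. By \eqref{loc}, $\|(1-P_{S'})U^{\pm1}P_S\|_{\rm HS}\ll R^{-5}$. Up to errors of this size, $P_S=UP_{S'}U^*P_S$ and $UP_S=P_{S'}UP_S$. This proves (ii).
\end{proof}

\subsection{}
The distance of $\xi$ from the resonances is measured by
$$
d(\xi)=\min\{|\theta|^4|\theta\cdot\xi|:\ \theta\in L,\ 0<|\theta|\leq R^\epsilon\}.
$$
The minimum is attained at a primitive $\theta$. Unless stated otherwise, we use Proposition \ref{nf}(ii) with $t=\rho R^{-\eta}$. Moving $\xi$ by this distance changes $d(\xi)$ by less than $\rho$.

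\subsection{Corollary}\label{nonres}
{\em If $\xi\in\cA'$ and $d(\xi)\geq3\rho$, then $\|(H_1-E'_\xi)Ue_\xi\|\ll R^{-10}$ for a real number $E'_\xi$. For $k=3$ we have $E'_\xi=E_\xi+O(\rho^{-2})$. For $k=2$ and $\omega=\rho/R$ we have $E'_\xi=E_\xi+O(R^3\rho^{-4})$.}

\begin{proof}
The cutoff in the definition of $F^\res$ vanishes at $(\theta,\xi+\frac12\theta)$ for $0<|\theta|\leq R^\epsilon$, and larger $\theta$ are negligible. So we may take $E'_\xi=|\xi|^2+(Ze_\xi,e_\xi)$. For $k=3$ use $Z-Q_1\in S(\rho^{-2})$.

For $k=2$ put $y_\theta=(Ye_\xi,e_{\xi+\theta})=-2\hat A(\theta)\cdot\xi+\hat Q_1(\theta)$ for $0<|\theta|\leq R^\epsilon$, and note that $|y_{-\theta}|=|y_\theta|$. Up to a negligible error, the diagonal entry of the commutator in \eqref{Z} is the following sum over these $\theta$:
$$
-\sum_\theta\frac{|y_\theta|^2}{2\theta\cdot\xi+|\theta|^2}
=\sum_\theta\frac{|\theta|^2|y_\theta|^2}{4(\theta\cdot\xi)^2-|\theta|^4}
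=\sum_\theta\frac{|\theta|^2|\hat A(\theta)\cdot u|^2}{(\theta\cdot u)^2}+O\Big(\frac{R}{\rho^2}\Big),
$$
where $u=\xi/|\xi|$. As $\hat A(\theta)\cdot\theta=0$, the last summand equals $|\hat B(\theta)|^2(\theta\cdot u)^{-2}-|\hat A(\theta)|^2$. We have $|\theta\cdot u|\geq\omega|\theta|^{-4}$ in this sum, and the mean of $Q_1$ is $\bar V+\sum_{\theta\neq0}|\hat A(\theta)|^2$. The claim follows, since $R\rho^{-2}\leq R^3\rho^{-4}=M\delta^2$.
\end{proof}

\section{Diophantine conditions}\label{secdio}

In this section and the next, $k=2$ and $L$ or $\alpha$ is diophantine. We use repeatedly a consequence of Pick's theorem: if the points of a translate of $L$ in a convex set are not collinear, their number is at most a constant times the area of the set.

\subsection{Lemma}\label{unbal}
{\em Let $\Pi(T_1,T_2)$ be the number of $(h,w)\in L^2$ with $0<|h|\leq T_1$, $0<|w|\leq T_2$ and $|h\cdot w|\leq1$. If $L$ is diophantine, then $\Pi(T_1,T_2)\ll T_1T_2$.}

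\begin{proof}
Theorem \ref{MM} with $\alpha=0$, applied to the pairs $(h+w,h-w)$, gives $\Pi(T,T)\ll T^2$. In general we may assume $T_1=tT$ and $T_2=T/t$ with $t\geq1$. For each $w$ let $n(w)$ be the number of admissible $h$. If these are not all on a line through $0$, then $n(w)\ll T_1/|w|$, and such $w$ contribute $O(T_1T_2)$. So do the $w$ with $n(w)\leq2t$.

For the remaining $w$, the admissible $h$ are the multiples $jh_0$, $0<|j|\leq n(w)/2$, of one vector. At least $n(w)/2t$ of them satisfy $|h|\leq T$ and $|h\cdot w|\leq1/t$. These $w$ therefore contribute at most
$$
2t\,\#\{(h,w):\ 0<|h|\leq T,\ 0<|w|\leq T/t,\ |h\cdot w|\leq1/t\}.
$$
Fix $h$ and dilate the range of $w$ by $t$. This multiplies the number of lattice points on each ray by at least $t/2$. The last expression is thus at most $4\Pi(T,T)$.
\end{proof}

\subsection{Proposition}\label{sector}
{\em Let $R^{-1/2}\log R\leq\sigma\leq1$ and $1\leq\ell\leq R$. Let $S$ be the part of $\cA'$ in a sector of opening $\sigma$ with vertex $0$. Then
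$$
\#\{(\xi,\xi')\in S^2:\ ||\xi|^2-|\xi'|^2|\leq\ell\}\ll R^2(\sigma^2\ell+\sigma),
$$
uniformly in the position of the sector.}

\subsection{Proof of Proposition \ref{sector}}
There are $O(\sigma R^2)$ pairs with $\xi=\xi'$. For the others put $h=\xi-\xi'\in L$ and $w=\xi+\xi'\in L-2\alpha$, so that $|h\cdot w|\leq\ell$.

\subsubsection{}
Since $||\xi|-|\xi'||\ll1$, we have $|h|\ll\sigma R$. The vector $w$ lies in the sector and $R\ll|w|\leq6R$. Hence the component of $h$ along the axis of the sector is $O(1+\sigma|h|)$, and $O(K+\sigma K^2)$ vectors $h$ with $K\leq|h|<2K$ can occur. Fix a dyadic $K$ with $1\ll K\ll\sigma R$, and put
$$
n(h)=\#\{w\in L-2\alpha:\ |w|\leq6R,\ |h\cdot w|\leq\ell\},\qquad n_0=\ell R/K\gg\ell .
$$
Call $h$ {\em singular} if $n(h)>C_0n_0$, where $C_0$ is a large constant. (Such $h$ play the role of the quasinull subspaces in \cite{EMM}.) The nonsingular $h$ contribute
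$$
\ll\sum_K(K+\sigma K^2)\,\ell R/K\ll\ell R\log R+\sigma^2\ell R^2\ll\sigma^2\ell R^2 .
$$
It remains to prove, for each $K$,
\begin{equation}\label{sing}
\sum_{h\text{ singular}}n(h)\ll KR .
\end{equation}

The points counted by $n(h)$ lie in a convex set of area $O(n_0)$. For singular $h$ they are therefore collinear, and form a progression with a primitive difference $v\in L$. If $w$ is one of them and $n\leq n(h)$, then
\begin{equation}\label{v}
|v|\leq24R/n,\qquad|h\cdot v|\leq4\ell/n,\qquad|\det(w,v)|\leq48n_0/n .
\end{equation}
The last inequality follows from $|h|\,|\det(w,v)|=|(h\cdot w)v-(h\cdot v)w|$.

\subsubsection{}
Suppose $L$ is diophantine, and take $n=n(h)$, which is at least $8\ell$. The vectors $jv$ with $1\leq j\leq n/4\ell$ satisfy $|jv|\leq6R/\ell$ and $|h\cdot jv|\leq1$. The sum in \eqref{sing} is thus at most $8\ell\,\Pi(2K,6R/\ell)$, and Lemma \ref{unbal} applies.

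\subsubsection{}
Suppose $\alpha$ is diophantine. Fix a dyadic $n$ with $n_0\ll n\ll R$, and consider the singular $h$ with $n\leq n(h)<2n$. Let $\mathcal V$ be the set of their vectors $v$. In coordinates with respect to $L$, \eqref{v} shows that these lie in a box of side $T\asymp R/n$ and satisfy
$$
\|2(\alpha_1v_2-\alpha_2v_1)\|_\ZZ\ll n_0/n .
$$
The exponential sum over the box of $q$ times this linear form is $O(Tq^\kappa)$. The Erd\H os--Tur\'an inequality gives $\#\mathcal V\ll T^2(n_0/n+1/J)+TJ^\kappa$ for all $J\geq1$. With $c=1/(\kappa+1)$ and $J\asymp T^c$ we obtain
\begin{equation}\label{V}
\#\mathcal V\ll(R/n)^2\big(n_0/n+(n/R)^c\big).
\end{equation}

For $v\in\mathcal V$ consider the lattice points in $\{h:|h|\leq2K,\ |h\cdot v|\leq4\ell/n\}$. If they are not collinear, there are $O(K\ell/n|v|)$ of them. Summing over $|v|\leq24R/n$, we find $O(K\ell R/n^2)$ vectors $h$ of this kind. They contribute $O(K^2n_0/n)$ to \eqref{sing}.

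Otherwise they are the multiples of a primitive vector $h_0$ determined by $v$. At most $\#\mathcal V$ distinct $h_0$ arise, and the sum of their inverse lengths is $O((\#\mathcal V)^{1/2})$. So there are $O(K(\#\mathcal V)^{1/2})$ vectors $h$ of this kind. By \eqref{V} they contribute
$$
\ll KR\big((n_0/n)^{1/2}+(n/R)^{c/2}\big).
$$
Both contributions sum over dyadic $n$ to $O(KR)$. This proves \eqref{sing}.
\qed

\subsection{Corollary}\label{zone}
{\em Let $R^{-1/2+\eta}\leq\omega\leq1$ and $S\subset\{\xi\in\cA':d(\xi)\leq9\omega R\}$. Suppose that $E'_\xi=E_\xi+O(\omega^{-2+\eta})$ for $\xi\in S$. Then
$$
\Big\|\sum_{\xi\in S}\langle E'_\xi-\lambda\rangle^{-2}\Big\|_I\ll R\,\omega^{\eta/2}.
$$}

\begin{proof}
The direction of each $\xi\in S$ is within $O(\omega|\theta|^{-5})$ of a direction perpendicular to some $\theta$ with $0<|\theta|\leq R^\epsilon$. For each $\theta$, cover these directions by $O(\omega^{-\eta})$ sectors of opening $\sigma\asymp\omega^{1+\eta}|\theta|^{-5}$, with $\sigma\leq1$. Note that $\sigma\gg R^{-1/2+\eta/4}$.

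On one sector $f_\omega$ varies by $O(\omega^{-3}\sigma)$. Hence $|E'_\xi-E'_{\xi'}|\leq1$ implies $||\xi|^2-|\xi'|^2|\leq\ell$ with $\ell\asymp\omega^{-2+\eta}$, and $\ell\leq R$. By Lemma \ref{pairs} and Proposition \ref{sector}, the sum over this sector has norm $O(R\sigma\ell^{1/2}+R\sigma^{1/2})$. The total is
$$
\ll R\sum_{\theta\neq0}\big(|\theta|^{-5}\omega^{\eta/2}+|\theta|^{-5/2}\omega^{(1-\eta)/2}\big)\ll R\,\omega^{\eta/2}.
\qedhere
$$
\end{proof}

\section{The Main Theorem in dimension two}\label{secmain}

We need two lemmas on the resonant zones. In both of them $Q_1$ is taken to be constant, so that $H-H_1$ is a fixed bounded operator.

\subsection{Lemma}\label{core}
{\em For $S=\{\xi\in\cA:d(\xi)\leq8R^{1/2+\eta}\}$ we have $\|m_S\|_I=o(R)$.}

\begin{proof}
For primitive $\theta$ with $|\theta|\leq R^\epsilon$, let $p$ and $n$ be the components of $\xi$ along $\theta$ and along a unit vector $\nu\perp\theta$. The set $S$ is covered by the $O(R^{2\epsilon})$ strips $S_\theta=\{\xi\in\cA:|p|\leq CR^{1/2+\eta}\}$. Hence
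\begin{equation}\label{L1}
\int m_S\,d\lambda=\pi\,\#S\ll R^{3/2+\eta+2\epsilon}.
\end{equation}

We next bound $m_{S_\theta}$ pointwise. Cut each progression $\xi+\ZZ\theta$ into blocks of $J=\lfloor R^{1/3}\rfloor$ consecutive points. Let $S'$ be the union of the blocks within distance $R^{1/2}$ of $S_\theta$. On $S'$ we have $|p|\ll R^{1/2+\eta}$ and $|n|\asymp R$. Apply Proposition \ref{nf} with $\rho=R^{3/4}$ and $t=R^{1/2}$. Then $m_{S_\theta}\leq2m^U_{S'}+O(1)$ and $Z-\tilde W\in S(R^{1/2})$.

Let $\xi\in S'$ and $0<|\theta'|\leq R^\epsilon$. If $\theta'$ is a multiple of $\theta$, the resonant cutoff equals $1$ at $(\theta',\xi+\frac12\theta')$. Otherwise $|\theta'\cdot\nu|\gg R^{-\epsilon}$, so $|\theta'\cdot\xi|\gg R^{1-\epsilon}$ and the cutoff vanishes. Therefore
$$
\tilde W^\res e_\xi=n\,\beta(\theta\cdot x)\,e_\xi+O(R^{-10}),\qquad
\beta(y)=-2\sum_{j\neq0}(\hat A(j\theta)\cdot\nu)\,\e^{\i jy}.
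$$
The function $\beta$ is real, and $\beta$ and $\beta'$ are bounded uniformly in $\theta$.

The span of the block starting at $\xi_0=(p_0,n)$ has the orthonormal basis
$$
v=J^{-1/2}\sum_{j=0}^{J-1}\e^{-\i jy}e_{\xi_0+j\theta},\qquad y\in\tfrac{2\pi}J\{0,\dots,J-1\}.
$$
Since $|v(x)|^2$ is the Fej\'er kernel at $\theta\cdot x-y$, we have $\|(\beta(\theta\cdot x)-\beta(y))v\|\ll J^{-1/2}$. On the block, $|\xi|^2$ varies by $O(R^{1/2+\eta}J|\theta|)$. It follows that
$$
\|(H-E)Uv\|\ll r:=R^{5/6+2\eta},\qquad E=n^2+p_0^2+n\beta(y).
$$

We count the $v$ for which $E$ lies in a given interval of length $r$. As $E=n^2+O(R^{1+2\eta})$, and the values of $n$ are spaced $\gg R^{-\epsilon}$ apart, there are $O(R^{2\eta+\epsilon})$ choices of $n$. There are $J$ choices of $y$. Then $p_0^2$ is confined to an interval of length $r$, which leaves $O(r^{1/2}/J)$ blocks. The count is thus $O(R^{2\eta+\epsilon}r^{1/2})$.

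A Hilbert--Schmidt norm can be computed in any orthonormal basis, so $m^U_{S'}=\sum_vm_{Uv}$. By Lemma \ref{qm} this is $O(R^{2\eta+\epsilon}r^{1/2})$. Summing over $\theta$ gives $m_S\ll R^{5/12+3\eta+3\epsilon}$. With \eqref{L1} we obtain $\|m_S\|_I^2\ll R^{23/12+5\eta}=o(R^2)$.
\end{proof}

\subsection{Lemma}\label{reso}
{\em Fix $0<\omega\leq1$ and let $S=(\Lambda\setminus\cA)\cup\{\xi\in\cA:d(\xi)\leq4\omega R\}$. Then
$$
\limsup_{R\to\infty}R^{-1}\|m_S\|_I\ll\omega^{\eta/2}.
$$}

\begin{proof}
By Lemmas \ref{far} and \ref{core} it suffices to treat the sets
$$
S_\rho=\{\xi\in\cA:4\rho<d(\xi)\leq8\rho\},\qquad\rho=2^{-j}\omega R\geq R^{1/2+\eta},\quad j\geq1 .
$$
Use the normal form with this $\rho$, and put $\omega'=\rho/R$ and $S'=\{\xi\in\cA':3\rho\leq d(\xi)\leq9\rho\}$. For $\xi\in S'$, Corollary \ref{nonres} gives $\|(H-E'_\xi)Ue_\xi\|\ll1$. By Proposition \ref{nf}(ii) and Lemma \ref{qm},
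$$
m_{S_\rho}\ll\sum_{\xi\in S'}\langle E'_\xi-\lambda\rangle^{-2}+R^{-10}.
$$
Since $R^3\rho^{-4}\leq\omega'^{-2}R^{-2\eta}\leq\omega'^{-2+\eta}$, Corollary \ref{zone} applies with $\omega'$ in place of $\omega$. Hence $\|m_{S_\rho}\|_I\ll R(2^{-j}\omega)^{\eta/2}$. Now sum over $j$.
\end{proof}

\subsection{Proof of the Main Theorem for $k=2$}\label{proof2}
Fix $\omega$ and $\zeta>0$, and choose $Q_1$ with $\|Q-Q_1\|_{L^2}\leq\zeta$. Take the normal form with $\rho=\omega R$, and put $\cN=\{\xi\in\cA':d(\xi)\geq3\rho\}$. We have
$$
\Theta_\varphi(\lambda)=\sum_{\xi\in\Lambda}\big(\varphi(H-\lambda)Ue_\xi,Ue_\xi\big).
$$

By Lemma \ref{qm} and Proposition \ref{nf}(ii), the terms with $\xi\notin\cN$ contribute $O(m_S)+O_{Q_1}(R^{-10})$, where $S$ is the set in Lemma \ref{reso}. For $\lambda\in I$ and large $R$, only $\xi\in\cA'$ occur in $\Theta^*_\varphi$, and those outside $\cN$ are covered by Corollary \ref{zone}. In both sums, therefore, the part with $\xi\notin\cN$ has norm at most $(C\omega^{\eta/2}+o(1))R$, where $C$ is independent of $\omega$ and $Q_1$.

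Now let $\xi\in\cN$. On $\ell^1(\Lambda)$ the norm of $\Gamma\tilde W$ is $O(1/\omega)$, independently of $Q_1$, and the norm of $\Gamma(Z-\tilde W)$ tends to zero. So $\|Ue_\xi\|_{L^\infty}\leq\e^{C/\omega}$ for large $R$. Corollary \ref{nonres} then gives
$$
\|(H-E_\xi)Ue_\xi\|\leq\zeta\,\e^{C/\omega}+o(1).
$$
For small $\zeta$, Lemma \ref{qm} shows that the sums over $\cN$ in $\Theta_\varphi$ and $\Theta_\varphi^*$ differ by
$$
\ll(\zeta\,\e^{C/\omega}+o(1))\sum_{\xi\in\cA'}\langle E_\xi-\lambda\rangle^{-2}.
$$
The last sum has norm $O_\omega(R)$, by Lemma \ref{pairs} and \eqref{dir}. Let $R\to\infty$ and then $\zeta\to0$.
\qed

\section{The Main Theorem in dimension three}\label{sec3}

Assume the hypotheses of Theorem \ref{thm3}, with $\tau\geq1$. Now $s=1/R$, and we take $Q_1=V$, so that $H_1=H$. Put $c=1/(12\tau)$ and $\eta=\min(\frac1{100},\frac c4)$.

\subsection{Lemma}\label{slab}
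{\em Let $\theta\in\ZZ^3$ be primitive with $|\theta|\leq R^\epsilon$, and let $R^{1/3}\leq\rho\leq R$ and $0<\Delta\leq1$. The number of pairs $\xi,\xi'$ in $\{\xi\in\cA':|\theta\cdot\xi|\leq\rho\}$ with $||\xi|^2-|\xi'|^2|\leq\Delta$ is
$$
\ll R^{2+2\epsilon}\rho^2(\Delta+R^{-c}).
$$}

\begin{proof}
The vectors $h=\xi-\xi'$ and $w=\xi+\xi'+2\alpha$ lie in $\ZZ^3$, and $|h\cdot w-2\alpha\cdot h|\leq\Delta$. Thus $\|2\alpha\cdot h\|_\ZZ\leq\Delta$, and for given $h$ there are $O(\rho)$ possible values of $(h\cdot w,\theta\cdot w)$.

Let $b_1,b_2$ be a reduced basis of $\ZZ^3\cap\theta^\perp$, so that $1\leq|b_i|\ll|\theta|$. Put $\tilde h=(h\cdot b_1,h\cdot b_2)\in\ZZ^2$. Two vectors $w$ with the same values of $h\cdot w$ and $\theta\cdot w$ differ by $x_1b_1+x_2b_2$, where $x\cdot\tilde h=0$ and $|x|\ll R$. The number of $w$ is therefore $O(\rho+\rho R\gcd(\tilde h)/|\tilde h|)$ if $\tilde h\neq0$, and $O(\rho R^2)$ if $\tilde h=0$. The sum of these bounds over $|\tilde h|\ll R^{1+\epsilon}$ is $O(\rho R^{2+2\epsilon})$.

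For given $\tilde h$, the vector $h$ runs through $O(\rho)$ consecutive terms of a progression with difference $\theta$. By the Erd\H os--Tur\'an inequality with $R^c$ harmonics, the number of terms with $\|2\alpha\cdot h\|_\ZZ\leq\Delta$ is
$$
\ll\rho(\Delta+R^{-c})+(R^c|\theta|)^\tau .
$$
The last term is at most $R^{1/6}\leq\rho R^{-c}$.
\end{proof}

\subsection{Proof of the Main Theorem for $k=3$}
A set $S\subset\{\xi\in\cA':d(\xi)\leq5\rho\}$ is covered by $O(R^{3\epsilon})$ of these slabs. Let $g_\xi$, $\xi\in S$, be functions satisfying the conditions of Lemma \ref{pairs} with energies $E_\xi$. That lemma and Lemma \ref{slab} give
\begin{equation}\label{three}
\Big\|\sum_{\xi\in S}g_\xi\Big\|_I\ll R^{1/2+4\epsilon}\rho\,(\Delta+R^{-c})^{1/2}.
\end{equation}
Put $\rho_\pm=R^{1/2\pm\eta}$.

For $S=\{\xi\in\cA:d(\xi)\leq4\rho_-\}$ we use $\|(H-E_\xi)e_\xi\|\ll1$. Lemma \ref{qm} and \eqref{three} with $\Delta=1$ give $\|m_S\|_I\ll R^{1-\eta+4\epsilon}=o(R)$.

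For $S=\{\xi\in\cA:4\rho_-<d(\xi)\leq4\rho_+\}$ we use the normal form with $\rho=\rho_-$. On $S'=\{\xi\in\cA':3\rho_-\leq d(\xi)\leq5\rho_+\}$, Corollary \ref{nonres} gives $\|(H-E_\xi)Ue_\xi\|\ll R^{-1+2\eta}$. Proposition \ref{nf}(ii), Lemma \ref{qm} and \eqref{three} with $\Delta=R^{-1+2\eta}$ yield $\|m_S\|_I\ll R^{1+\eta+4\epsilon-c/2}=o(R)$.

Finally take the normal form with $\rho=\rho_+$, put $\cN=\{\xi\in\cA':d(\xi)\geq3\rho_+\}$, and expand the trace as in \ref{proof2}. By the last two paragraphs and Lemma \ref{far}, the terms of $\Theta_\varphi$ with $\xi\notin\cN$ have total norm $o(R)$. The same holds for $\Theta^*_\varphi$, by \eqref{three} with $\Delta=s$. For $\xi\in\cN$ we have $\|(H-E_\xi)Ue_\xi\|\ll sR^{-2\eta}$. By Lemma \ref{qm}, the two sums over $\cN$ differ by
$$
\ll R^{-2\eta}\sum_{\xi\in\cA'}\Big\langle\frac{E_\xi-\lambda}s\Big\rangle^{-2}.
$$
Lemma \ref{pairs} and Theorem \ref{Mar} show that this has norm $O(R^{1-2\eta})$.
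\qed

\begin{thebibliography}{99}

\bibitem{BLM}
D.~Bambusi, B.~Langella and R.~Montalto, On the spectrum of the Schr\"odinger operator on $\TT^d$: a normal form approach, {\em Comm. Partial Differential Equations} {\bf 45} (2020) 303--320.

\bibitem{BT}
M.V.~Berry and M.~Tabor, Level clustering in the regular spectrum, {\em Proc. Roy. Soc.} A {\bf 356} (1977) 375--394.

\bibitem{EMM}
A.~Eskin, G.~Margulis and S.~Mozes, Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular 2-tori, {\em Ann. of Math.} {\bf 161} (2005) 679--725.

\bibitem{FKT}
J.~Feldman, H.~Kn\"orrer and E.~Trubowitz, The perturbatively stable spectrum of a periodic Schr\"odinger operator, {\em Invent. Math.} {\bf 100} (1990) 259--300.

\bibitem{Fr}
L.~Friedlander, On the spectrum of the periodic problem for the Schr\"odinger operator, {\em Comm. Partial Differential Equations} {\bf 15} (1990) 1631--1647.

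\bibitem{Ka}
Yu.~Karpeshina, Spectral properties of the periodic magnetic Schr\"odinger operator in the high-energy region. Two-dimensional case, {\em Comm. Math. Phys.} {\bf 251} (2004) 473--514.

\bibitem{KMW}
W.~Kim, J.~Marklof and M.~Welsh, Values of ternary quadratic forms at integers and the Berry--Tabor conjecture for 3-tori, arXiv:2601.03209.

\bibitem{LMW}
E.~Lindenstrauss, A.~Mohammadi and Z.~Wang, Quantitative equidistribution and the local statistics of the spectrum of a flat torus, arXiv:2305.18261.

\bibitem{MM}
G.~Margulis and A.~Mohammadi, Quantitative version of the Oppenheim conjecture for inhomogeneous quadratic forms, {\em Duke Math. J.} {\bf 158} (2011) 121--160; arXiv:1001.2756.

\bibitem{M1}
J.~Marklof, Pair correlation densities of inhomogeneous quadratic forms, {\em Ann. of Math.} {\bf 158} (2003) 419--471.

\bibitem{M2}
J.~Marklof, Pair correlation densities of inhomogeneous quadratic forms II, {\em Duke Math. J.} {\bf 115} (2002) 409--434; correction, {\bf 120} (2003) 227--228.

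\bibitem{PS}
L.~Parnovski and A.V.~Sobolev, Bethe--Sommerfeld conjecture for periodic operators with strong perturbations, {\em Invent. Math.} {\bf 181} (2010) 467--540.

\bibitem{RW}
Z.~Rudnick and I.~Wigman, The Robin problem on rectangles, arXiv:2103.15129.

\bibitem{Sa}
P.~Sarnak, Values at integers of binary quadratic forms, {\em Harmonic Analysis and Number Theory}, CMS Conf. Proc. {\bf 21} (1997) 181--203.

\bibitem{Sch}
W.M.~Schmidt, {\em Diophantine Approximation}, Lecture Notes in Math. {\bf 785} (Springer, 1980).

\end{thebibliography}
\end{document}
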